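\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{fullpage}
\usepackage{amssymb,amsmath,amsthm,dsfont}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\1}{\mathds{1}}
\renewcommand{\d}{\,\mathrm{d}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\title{Cubes minimize the percolation threshold\\ among symmetric convex grains in high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compare Boolean models whose grains are translates of a symmetric convex body of given volume.
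Gou\'er\'e and Lab\'ey proved that the percolation threshold does not depend on the body in the limit of infinite dimension.
We determine the best body in each sufficiently high dimension: the threshold is minimal exactly for parallelotopes.
We also bound the excess over the minimum from below, linearly in the distance to parallelotopes.
The proof combines a stability theorem in convex geometry with estimates on pivotal vertices and edges which hold up to the critical point.
\end{abstract}

\section{Introduction and main results}

\subsection{Setting}

\paragraph{Boolean model.}
Let $\cK(d)$ be the set of convex bodies $K\subset\R^d$ with $K=-K$ and volume $|K|=1$.
Given $K\in\cK(d)$ and $\lambda>0$, place a grain $x+\frac12K$ at each point $x$ of a Poisson process of intensity $\lambda$.
Join $x$ and $y$ when their grains meet, which happens when $x-y\in K$.
Whatever $K$, the resulting graph has mean degree $\lambda$.

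\paragraph{Percolation threshold.}
We write $\lambda_c(K)$ for the infimum of the intensities at which this graph has an infinite component.
It is invariant under linear maps which preserve volume.
Let $Q=[-1/2,1/2]^d$ be the cube, and let $B\in\cK(d)$ be the Euclidean ball.
A parallelotope is the image of $Q$ by an invertible linear map.

\subsection{Known results}

\paragraph{The limit.}
The following result is due to Penrose \cite{Penrose} for the ball and to Gou\'er\'e and Lab\'ey \cite{GL} in general.

\begin{theorem}[\cite{Penrose,GL}]
As $d\to\infty$, $\ \sup_{K\in\cK(d)}|\lambda_c(K)-1|\to0$.
\end{theorem}

\paragraph{The role of the shape.}
This leaves open the comparison of different grains in a given dimension.
Let $X_K,X'_K$ be independent and uniform on $K$, and set
\[
T(K)=\P[X_K+X'_K\in K].
\]
This is the probability that two neighbours of a vertex are adjacent.
Gou\'er\'e and Lab\'ey point to $T(K)$ as a measure of the loss of efficiency due to geometry.
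Since it is maximal for the ball by Riesz's inequality, they ask whether $\lambda_c$ is also maximal for the ball \cite[Section 3.2.2]{GL}.
In the plane, the confidence intervals of Balister, Bollob\'as and Walters \cite{BBW} put $\lambda_c(Q)$ near $4.395$ and $\lambda_c(B)$ near $4.51$.
Dickson and Heydenreich \cite{DH} used the lace expansion to expand the threshold in high dimension for several models, including the ball and the cube.
For the cube, their result gives $\lambda_c(Q)=1+(3/4)^d+O((2/3)^d)$.
Such expansions cannot identify an optimal shape, since their error terms do not vanish when two shapes approach each other.

The optimization of the shape was initiated by Jonasson \cite{Jonasson}.
He proved that triangles minimize the threshold among planar convex grains of given area.
Roy and Tanemura \cite{RT} proved that they are the only minimizers, and compared the regular polytopes of $\R^3$.
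These results rest on inclusions between difference bodies: a triangle wins because it has more neighbours.
No such argument is available in $\cK(d)$, where all the grains have the same mean degree.

\subsection{Our main results}

\paragraph{Framework.}
We measure the distance from $K\in\cK(d)$ to parallelotopes by
\[
\delta(K)=1-\max\big\{|K|/|P| : P\text{ is a parallelotope containing }K\big\}.
\]
Thus $0\le\delta(K)<1$, and $\delta(K)=0$ if and only if $K$ is a parallelotope.

\paragraph{Result.}
We solve the minimization problem in $\cK(d)$ in all sufficiently high dimensions.

\begin{theorem}\label{t:main}
There exist $d_0$ and $C$ such that, for all $d\ge d_0$ and all $K\in\cK(d)$,
\[
\lambda_c(K)\ \ge\ \lambda_c(Q)+e^{-C(\ln d)^2}\Big(\frac34\Big)^d\delta(K).
\]
In particular, the minimum of $\lambda_c$ on $\cK(d)$ is attained by parallelotopes and by no other body.
This minimum is $1+(3/4)^d+O((2/3)^d)$.
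\end{theorem}

The theorem also says something about grains which are not symmetric.
If the grains are translates of a convex body $G$, the mean degree is $\lambda|G-G|$.

\begin{corollary}
Let $d\ge d_0$. Among all convex bodies $G\subset\R^d$, the mean degree at the percolation threshold is minimal exactly for translates of parallelotopes.
\end{corollary}

\begin{proof}
The critical mean degree is $\lambda_c(K)$, where $K\in\cK(d)$ is a dilate of $G-G$.
It remains to consider the case $G-G=[-1,1]^d$.
Then $G\subset[0,1]^d$ after a translation.
Each vertex of $[-1,1]^d$ is a difference of two points of $G$, and these must be opposite vertices of $[0,1]^d$.
Hence $G=[0,1]^d$.
\end{proof}

The geometric half of the proof is the following stability theorem. Note that $T(Q)=(3/4)^d$.

\begin{theorem}\label{t:geom}
There exist $d_0$ and $C$ such that, for all $d\ge d_0$ and all $K\in\cK(d)$,
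\[
T(K)\ \ge\ \Big(\frac34\Big)^d\Big(1+e^{-C(\ln d)^2}\delta(K)\Big).
\]
\end{theorem}

Without the remainder term, this is a short consequence of the Brunn--Minkowski inequality, for which we claim no priority.
The point of Theorem \ref{t:geom} is that the remainder is linear in $\delta(K)$, with a constant which is not exponentially small.
Both features matter, because the effects on $\lambda_c$ which $T$ does not capture are exponentially small in $d$ and of first order in $\delta(K)$.

\paragraph{Open questions.}
We have not computed $d_0$, and the proof says nothing about low dimensions.
We expect parallelotopes to be the only minimizers for every $d\ge2$.
The opposite problem, that of the maximum, is not considered here.

\paragraph{Organization of the paper.}
Section \ref{s:tools} collects the tools.
Theorem \ref{t:geom} is proved in Section \ref{s:geom} and Theorem \ref{t:main} in Section \ref{s:main}.
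Each of these two sections starts with a plan.
The appendix justifies two differential formulas.

\section{Some tools and notations}\label{s:tools}

\subsection{Constants and convolutions for the cube}

The letters $c,C$ denote positive absolute constants which may change from line to line. We set
\[
\alpha=(3/4)^d,\qquad\beta=(2/3)^d,\qquad\delta_d=e^{-500(\ln d)^2},\qquad g_K=\1_K*\1_K .
\]
We have $T(K)=\int_Kg_K=\1_K^{*3}(0)$.
For $x\in Q$ and $t_j=2|x_j|$,
\[
g_Q(x)=\prod_j\Big(1-\frac{t_j}2\Big),\qquad \1_Q^{*3}(x)=\prod_j\frac{3-t_j^2}4 .
\]
In particular $\1_Q^{*3}(0)=\alpha$ and $\1_Q^{*4}(0)=\beta$.
On $[0,1]$ we have $3(3-t^2)^2\le27-15t^2\le16(2-t)$. Therefore
\begin{equation}\label{e:cube}
\1_Q^{*3}\le\sqrt{\beta g_Q}\quad\text{on }Q.
\end{equation}

\subsection{Convex bodies}

We refer to \cite{Schneider} for background.
Let $K\in\cK(d)$.
We denote by $\|\cdot\|_K$ its norm, by $h_K$ its support function and by $K^\circ=\{h_K\le1\}$ its polar body.
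Let $A\in\partial K^\circ$ be the gradient of $\|\cdot\|_K$ at a uniform random point of $K$, independent of $X_K$.
With this notation, Minkowski's first inequality reads
\begin{equation}\label{e:minkowski}
\E\,h_P(A)\ge|P|^{1/d}\quad\text{for every convex body }P.
\end{equation}
By Cauchy's formula, $\frac d2\E|A\cdot u|$ is $\|u\|_2$ times the volume of the projection of $K$ on $u^\perp$.
Integrating over the chords parallel to $u$, of which the longest passes through $0$, we get
\begin{equation}\label{e:cauchy}
g_K(u)\ge1-\frac d2\,\E|A\cdot u|\qquad\text{and}\qquad\|u\|_K\le d\,\E|A\cdot u|.
\end{equation}

Let $a\in\partial K^\circ$.
The variable $a\cdot X_K$ has an even log-concave density $f$ on $[-1,1]$, which is thus non-increasing on $[0,1]$.
In particular $\E(a\cdot X_K)^2\le1/3$.
Moreover $f\le d/2$, because $K$ contains a double cone over its central section.
We set
\[
e(a)=\frac12-\E|a\cdot X_K| .
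\]
The function $H(s)=\P[|a\cdot X_K|\le s]-s$ is concave on $[0,1]$, vanishes at both ends and has integral $e(a)$.
Hence $0\le H\le2e(a)$. As $H'=2f-1$, we obtain, for $0<s<1$,
\begin{equation}\label{e:marginal}
1-\frac{2e(a)}{1-s}\le2f(s)\le1+\frac{2e(a)}s,\qquad\E(a\cdot X_K)^2\ge\frac13-2e(a).
\end{equation}

We say that a symmetric convex body is \emph{well placed} if it is contained in $Q$ and contains the centres of the facets of $Q$.

\begin{lemma}\label{l:position}
Every $K\in\cK(d)$ has a well placed linear image of volume $1-\delta(K)$.
\end{lemma}

\begin{proof}
This is Auerbach's argument.
A parallelotope of minimal volume containing $K$ has the form $\{x:|a_i\cdot x|\le1\text{ for all }i\}$, where $a_1,\dots,a_d\in K^\circ$ maximize $|\det(a_1,\dots,a_d)|$.
The centres of its facets are the $\pm b_i$, where $(b_i)$ is the dual basis.
By Cramer's rule and maximality, $|a\cdot b_i|\le1$ for all $a\in K^\circ$. So $b_i\in K$.
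\end{proof}

\subsection{Three inequalities}

The first one is a consequence of the stability theorem of Figalli, Maggi and Pratelli for the Brunn--Minkowski inequality.

\begin{theorem}[\cite{FMP}]\label{t:FMP}
Let $F,G$ be convex bodies in $\R^n$ such that $|F|=|G|$ and $|\frac12(F+G)|\le(1+\epsilon)|F|$.
There exists $x$ such that $|F\cap(G+x)|\ge(1-Cn^9\sqrt\epsilon)|F|$.
\end{theorem}

The second one is the sharp Young inequality \cite{Beckner}, in the case $\|f*h\|_3\le\alpha^{1/2}\|f\|_{3/2}\|h\|_{3/2}$.
For $K\in\cK(d)$ it gives
\begin{equation}\label{e:young}
\int g_K^3\le\alpha^{3/2}\qquad\text{and}\qquad T(K)\le\alpha^{1/2}.
\end{equation}

The third one is hypercontractivity.
Equip $\{1,\dots,n\}^d$ with the uniform probability.
Write $f=\sum_{J\subset\{1,\dots,d\}}f_J$ for the orthogonal (Efron--Stein) decomposition of a function $f$.
The part $f_J$ depends only on the coordinates in $J$, and has mean zero in each of them.

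\begin{theorem}[{\cite[Chapter 10]{ODonnell}}]\label{t:hyper}
If $0<\kappa<1$ and $0\le\rho\le n^{-\kappa}\frac{1-\kappa}{1+\kappa}$, then
$\sum_J\rho^{|J|}\|f_J\|_2^2\le\|f\|_{2/(1+\kappa)}^2$.
\end{theorem}

\subsection{The random connection model}\label{s:rcm}

Let $\phi:\R^d\to[0,1]$ be even and integrable.
Join two points $x,y$ of a Poisson process of intensity $\lambda$ with probability $\phi(x-y)$, independently for all pairs.
Call this graph $\xi$. We write $\xi^x$ or $\xi^{x,y}$ when deterministic vertices are added, with their random edges.
Let $\cC$ be the cluster of $0$ in $\xi^0$, and set
\[
\tau(x)=\P[0\leftrightarrow x\text{ in }\xi^{0,x}],\qquad Z=\int\tau,\qquad\chi=\E\,\#\cC=1+\lambda Z,\qquad\lambda_T=\sup\{\lambda:\chi<\infty\}.
\]
Our model is the case $\phi=\1_K$.
Clearly $\lambda_T(K)\le\lambda_c(K)$, and equality holds by \cite{Meester,Ziesche}.

Besides the Mecke equation, we use two facts proved in \cite{HHLM}.
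\begin{itemize}
\item The BK inequality. The probability that given pairs of added vertices are joined by paths with no common edge and with disjoint interiors is at most the product of the corresponding values of $\tau$.
\item The stopping set property. Given the cluster $V$ of an added vertex, the rest of the graph is a random connection model on a Poisson process of intensity $\lambda\prod_{u\in V}(1-\phi(\cdot-u))$.
\end{itemize}
Here are four standard consequences.
Cutting a path after its first step, or at the vertices which appear when $\lambda$ increases by $h$, gives
\begin{equation}\label{e:first}
\phi\le\tau\le\phi+\lambda\phi*\tau
\end{equation}
and
\begin{equation}\label{e:sprinkle}
\tau_{\lambda+h}\le\sum_{n\ge0}h^n\tau_\lambda^{*(n+1)}.
\end{equation}
Next, let $a\in\cC$ and $u\in\cC\setminus\{0\}$.
A path from $u$ first meets a given path from $0$ to $a$ at $0$, at $u$, or at a third vertex.
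This gives the tree-graph bound \cite{AN}: for $f\ge0$,
\begin{equation}\label{e:tree}
\E\Big[\#\cC\sum_{u\in\cC\setminus\{0\}}f(u)\Big]\le\chi\int f\cdot(2\lambda\tau+\lambda^2\tau*\tau).
\end{equation}
Finally, for a finite set $V$, delete each Poisson vertex $v$ independently with probability $1-\prod_{u\in V}(1-\phi(v-u))$.
Let $\chi_V(y)$ be the expected size of the cluster of an added vertex $y$ after these deletions.
A vertex is lost only if a path from $y$ to it contains a deleted vertex. Hence
\begin{equation}\label{e:thin}
\chi\ \ge\ \chi_V(y)\ \ge\ \chi\Big(1-\lambda\sum_{u\in V}\tau*\phi(y-u)\Big).
\end{equation}

\section{Proof of Theorem \ref{t:geom}}\label{s:geom}

\subsection{Plan and intuition}

We prove two estimates.
The first one holds for all bodies but has a poor exponent.
It comes from a symmetrization, which shows that the marginals of $K$ are almost uniform in most normal directions when $T(K)$ is close to $\alpha$.

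\begin{prop}\label{p:global}
For all $d\ge3$ and $K\in\cK(d)$, $\ T(K)\ge\alpha\big(1+c\,d^{-192}\delta(K)^{16}\big)$.
\end{prop}

The second one concerns bodies close to the cube.
The mean of $g_Q$ over $\partial Q$ is $\frac23\alpha$.
We show that its mean over $Q\setminus K$ is smaller when $K$ is well placed.

\begin{prop}\label{p:local}
For $d$ large enough, if $K$ is well placed and $\delta=|Q\setminus K|\le\delta_d$, then
\[
3\int_{Q\setminus K}g_Q\le\alpha\delta\Big(2-\frac1{200d}\Big).
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{t:geom} using Propositions \ref{p:global} and \ref{p:local}]
Let $\delta=\delta(K)$. If $\delta>\delta_d$, use Proposition \ref{p:global} and $\delta^{16}\ge\delta_d^{15}\delta$.
Otherwise let $K'$ be given by Lemma \ref{l:position}. By a union bound,
\begin{equation}\label{e:union}
\1_{K'}^{*3}(0)\ge\alpha-3\int_{Q\setminus K'}g_Q\ge\alpha\Big(1-2\delta+\frac\delta{200d}\Big).
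\end{equation}
Hence $T(K)=(1-\delta)^{-2}\1_{K'}^{*3}(0)\ge\alpha(1+\delta/(300d))$ for $d$ large enough.
\end{proof}

\subsection{Proof of Proposition \ref{p:global}}

Fix $d\ge3$ and $K\in\cK(d)$, and set $\Delta=\E\,e(A)\in[0,1/2)$.

\subsubsection{Symmetrization}

\begin{lemma}\label{l:sym}
We have $T(K)\ge\alpha(1+\Delta^2)$.
\end{lemma}

The first step of the proof is the argument of Brascamp, Lieb and Luttinger \cite{BLL}.
It is applied here to the planar hexagon $\{|x|\le1,|y|\le1,|x-y|\le r\}$, while $K$ stays fixed.

\begin{proof}
For $0<r<2$, set
\[
D(r)=|\{(x,y)\in K^2:x-y\in rK\}|,\qquad\rho(r)=\frac{D(r)}{(r-r^2/4)^d}.
\]
Note that $\rho(1)=T(K)/\alpha$.
The change of variables $x=v$, $y=s+(1-r/2)v$ gives $D(r)=\int|F_s|\d s$, where
\[
F_s=\big\{v\in K:\ s+(1-r/2)v\in K,\ \ s-(r/2)v\in rK\big\}.
\]
Let $p=r(2-r)/2$ and $q=r(3-r)/2$.
If $v,v'\in F_s$, then $w=(v-v')/2$ belongs to $K$ and
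\[
s+pw=\frac r2\Big(s+\big(1-\frac r2\big)v\Big)+\Big(1-\frac r2\Big)\Big(s-\frac r2v'\Big)\in qK .
\]
Exchanging $v$ and $v'$ gives $s-pw\in qK$.
By the Brunn--Minkowski inequality, $|\frac12(F_s-F_s)|\ge|F_s|$. Therefore
\[
D(r)\le|\{(s,w):w\in K,\ s\pm pw\in qK\}|=\Big(\frac{q^2}{2p}\Big)^dD(r'),\qquad r'=\frac{2p}q=\frac{2(2-r)}{3-r}.
\]
One checks that $r-r^2/4=\frac{q^2}{2p}(r'-r'^2/4)$. Hence $\rho(r)\le\rho(r')$.
As $0<r'<4/3$ and $r'-1=(1-r)/(3-r)$, the iterates of $r\mapsto r'$ converge to $1$.
By continuity, $\rho(r)\le\rho(1)$ for all $r$.

On the other hand $D(r)=r^d\,\E\,g_K(rX_K)$. By \eqref{e:cauchy}, for $r\le2/d$,
\[
\rho(r)\ge\Big(1-\frac{rd}2\big(\frac12-\Delta\big)\Big)\Big(1+\frac{rd}4\Big).
\]
If $\Delta=0$, let $r\to0$.
Otherwise take $r=4\Delta/d$: the right-hand side is $(1-\Delta+2\Delta^2)(1+\Delta)\ge1+\Delta^2$.
\end{proof}

\subsubsection{Almost uniform marginals}

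\begin{lemma}\label{l:cylinder}
There exists an absolute constant $C_1\ge2$ with the following property.
Let $\epsilon>0$ be such that $\eta=C_1d^9\epsilon^{1/4}\le1/50$.
Say that $a\in\partial K^\circ$ is good if $e(a)\le\epsilon$.
For each good $a$ there exists $b$ with $a\cdot b=1$ such that every good $a'$ satisfies
\[
|a'\cdot b|\le12\eta\qquad\text{or}\qquad\min_\pm h_K(a'\pm a)\le24d\eta .
\]
\end{lemma}

\begin{proof}
We first show that $K$ is almost a cylinder.
Let $f$ be the density of $a\cdot X_K$, let $K_s=K\cap\{x:a\cdot x=s\}$ and let $t=1-\sqrt\epsilon$.
The $(d-1)$-volume of $K_s$ is proportional to $f(s)$.
By \eqref{e:marginal} and log-concavity,
\[
2f(t)\ge1-2\sqrt\epsilon,\qquad2f(0)\le\frac{2f(1/4)^2}{f(1/2)}\le\frac{(1+8\epsilon)^2}{1-4\epsilon}.
\]
So $f(0)\le(1+C\sqrt\epsilon)f(t)$.
As $\frac12(K_t-K_t)\subset K_0$, Theorem \ref{t:FMP} applies to $K_t$ and $-K_t$.
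It provides $b$ with $a\cdot b=1$ such that the symmetric convex set
\[
\Sigma=(K_t-tb)\cap(tb-K_t)\subset a^\perp
\]
has at least $1-Cd^9\epsilon^{1/4}$ times the volume of $K_t$.
Both $\Sigma+tb$ and $\Sigma-tb$ lie in $K$.
Thus the cylinder $\Gamma=\Sigma+[-t,t]b$ lies in $K$, and $|\Gamma|\ge1-\eta$ if $C_1$ is large enough.

Let $u\in\partial K^\circ$. The density of $u\cdot X_K$ is at most $d/2$, so $1/2\le|\Gamma|\le d\,h_\Gamma(u)$. Hence
\begin{equation}\label{e:hgamma}
h_K\le2d\,h_\Gamma .
\end{equation}

Now let $a'$ be good. Set $z=t\,a'\cdot b$ and $w=h_\Sigma(a')$.
Replacing $a'$ by $-a'$ if needed, we assume $z\ge0$. We have $z+w=h_\Gamma(a')\le1$.
Let $Y$ be uniform on $\Gamma$.
Then $a'\cdot Y$ is the sum of a uniform variable on $[-z,z]$ and of an independent symmetric unimodal variable on $[-w,w]$.
By \eqref{e:marginal} and $2\epsilon\le\eta$,
\[
\frac13-\eta\le\E(a'\cdot X_K)^2\le\E(a'\cdot Y)^2+\eta\le\frac{z^2+(1-z)^2}3+\eta .
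\]
So $z(1-z)\le3\eta$, and either $z\le6\eta$ or $z\ge1-6\eta$.
In the first case $|a'\cdot b|\le12\eta$.
In the second case $h_\Gamma(a'-a)=|z-t|+w\le12\eta$, and we conclude by \eqref{e:hgamma}.
\end{proof}

\subsubsection{Construction of a parallelotope}

Proposition \ref{p:global} follows from Lemma \ref{l:sym} and the next lemma.

\begin{lemma}
We have $\delta(K)\le50C_1d^{12}\Delta^{1/8}$.
\end{lemma}

\begin{proof}
Let $\epsilon>\sqrt\Delta$ and $\eta=C_1d^9\epsilon^{1/4}$.
It suffices to prove $\delta(K)\le50d^3\eta$, and we can assume $\eta\le1/(50d^2)$.
By Markov's inequality, $A$ is good with probability at least $1-\epsilon$.

Consider good vectors $a_1,\dots,a_k$ with $h_K(a_i\pm a_j)>24d\eta$ for $i\ne j$ and for both signs.
Let $b_1,\dots,b_k$ be given by Lemma \ref{l:cylinder}.
The matrix $(a_i\cdot b_j)$ has diagonal entries $1$, and its other entries are at most $12\eta<1/d$ in absolute value.
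If $k>d$, a principal submatrix of size $d+1$ is diagonally dominant, hence invertible. This is impossible in $\R^d$.
So $k\le d$, and we can take the family to be maximal.
Every good $a$ then satisfies $h_K(a\pm a_i)\le24d\eta$ for some $i$ and some sign.

Let $P=\{x:|a_i\cdot x|\le1\text{ for all }i\}$, which contains $K$. For $x\in P$, \eqref{e:cauchy} gives
\[
\frac{\|x\|_K}d\le\E|A\cdot x|\le1+(24d\eta+\epsilon)\|x\|_K\le1+\frac{\|x\|_K}{2d}.
\]
Thus $P\subset2dK$. In particular $k=d$ and $P$ is a parallelotope.
Moreover $h_P(A)\le2d$ always, and $h_P(A)\le1+48d^2\eta$ when $A$ is good.
By \eqref{e:minkowski},
\[
|P|^{1/d}\le1+48d^2\eta+2d\epsilon\le1+50d^2\eta .
\]
Hence $\delta(K)\le1-e^{-50d^3\eta}\le50d^3\eta$.
\end{proof}

\subsection{Proof of Proposition \ref{p:local}}

\subsubsection{Setup}

In this section we dilate everything by $2$.
The cube becomes $\mathsf Q=[-1,1]^d$, and $K\subset\mathsf Q$ contains the vectors $e_j$ of the canonical basis.
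Thus $\|\cdot\|_K\le\|\cdot\|_1$ and $\pm e_j\in K^\circ\subset\mathsf Q$.
Let $\mu$ be the uniform probability on $\mathsf Q$.
Let $\nu$ be the product probability whose marginals have density $(2-|t|)/3$ on $[-1,1]$.
We use the same letters in dimension $d-1$.

The measure $\nu$ is the image of $\alpha^{-1}g_Q\1_Q\d x$ by the dilation.
With $R=\mathsf Q\setminus K$ and $\delta=\mu(R)$, our aim is therefore
\begin{equation}\label{e:aim}
\nu(R)\le\frac23\Big(1-\frac1{400d}\Big)\delta .
\end{equation}
The set $R$ is a union of caps $\{x\in\mathsf Q:a\cdot x>1\}$ with $a\in K^\circ$.
We separate the shallow caps from the deep ones. Set $\eta=d^{-3}$ and
\[
K_1=\big\{x:a\cdot x\le1\text{ for all }a\in K^\circ\text{ such that }\|a\|_1\le1+\eta\big\}.
\]
Then $K\subset K_1\subset\mathsf Q\subset(1+\eta)K_1$.
For $d$ large enough, \eqref{e:aim} follows from the two bounds
\begin{equation}\label{e:two}
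\nu(\mathsf Q\setminus K_1)\le\frac23\Big(1-\frac1{300d}\Big)\delta,\qquad\nu(K_1\setminus K)\le52d^{-3}\delta .
\end{equation}

\subsubsection{Shallow caps}

\begin{lemma}\label{l:convex}
Let $\Phi\ge0$ be convex and continuous on $[-1,1]^m$, with $\Phi(0)=0$. Then
$\int\Phi\d\nu\le\big(1-\frac1{256m}\big)\int\Phi\d\mu$.
\end{lemma}

\begin{proof}
Averaging over changes of signs, we can assume that $\Phi$ is even in each coordinate.
It is then non-decreasing in each coordinate on $[0,1]^m$.
Under $\nu$, the absolute value of a coordinate has distribution function $t+t(1-t)/3$.
The inverse $\theta$ of this function satisfies $t\ge\theta(t)(1+(1-t)/3)$, and so $\theta(t)\le t(1-(1-t)/4)$.

Let $U$ be uniform on $[0,1]^m$ and let $M=\max_jU_j$.
Then $M$ has density $ms^{m-1}$ and is independent of $U/M$.
Set $h(s)=\Phi(sU/M)$. We have
\[
\int\Phi\d\mu=\E\,h(M),\qquad\int\Phi\d\nu=\E\,\Phi(\theta(U_1),\dots,\theta(U_m))\le\E\,h\Big(M-\frac{M(1-M)}4\Big).
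\]
Condition on $U/M$. The function $h$ is convex and non-negative, and $h(0)=0$.
It is thus a positive mixture of the functions $(s-1+b)_+$ with $0<b\le1$, and it suffices to treat one of them.

Let $\ell=\frac14\min(b,1/m)$.
For $s\in[1-2\ell,1-\ell]$ we have $h(s)\ge2\ell$, $s(1-s)/4\ge\ell/8$ and $ms^{m-1}\ge m/2$.
The difference between the two expectations is therefore at least $m\ell^2/16$.
Moreover $\E\,h(M)\le b\min(1,mb)=4bm\ell$.
The ratio is at least $\ell/(64b)\ge1/(256m)$.
\end{proof}

\begin{proof}[Proof of the first bound in \eqref{e:two}]
Consider the cone over the facet $\{x_d=1\}$. Its points are the $s(y,1)$ with $0\le s\le1$ and $y\in[-1,1]^{d-1}$.
On this cone, $\mu$ is $\frac12s^{d-1}\d s\,\mu(\mathrm dy)$.
The function $\Phi(y)=\|(y,1)\|_{K_1}-1$ is convex, takes its values in $[0,\eta]$ and vanishes at $0$.
The part $W$ of $\mathsf Q\setminus K_1$ in the cone is given by $s>1/(1+\Phi(y))$. Hence
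\[
\mu(W)=\frac1{2d}\int\big(1-(1+\Phi)^{-d}\big)\d\mu\ge\frac12(1+\eta)^{-d-1}\int\Phi\d\mu .
\]
The density of $\nu$ with respect to $\mu$ is $\prod_j\frac23(2-|x_j|)$.
At a point $s(y,1)$ of $W$, it is at most $(1+\eta)^d$ times its value at $(y,1)$, where the last factor equals $2/3$. Hence
\[
\nu(W)\le\frac12\cdot\frac23(1+\eta)^d\int\Phi\d\nu .
\]
By Lemma \ref{l:convex}, $\nu(W)\le\frac23(1+\eta)^{2d+1}\big(1-\frac1{256d}\big)\mu(W)$.
We sum over the $2d$ facets and recall that $\eta=d^{-3}$.
\end{proof}

\subsubsection{Deep caps}

Set $\sigma=\eta/(4d)$ and $D=\{x\in\mathsf Q:\|x\|_K>1+\sigma\}$.
The second bound in \eqref{e:two} is a consequence of the next two lemmas.

\begin{lemma}
We have $\nu(K_1\setminus K)\le13d^5\nu(D)$.
\end{lemma}

\begin{proof}
Let $x\in K_1\setminus K$ with $x\notin D$.
There exists $a\in K^\circ$ with $1<a\cdot x\le1+\sigma$. Since $x\in K_1$, we have $\|a\|_1>1+\eta$.
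Thus $\sum_j(|a_j|-a_jx_j)>\eta/2$, and $|a_j|-a_jx_j>2\sigma$ for some $j$.
As $|a_j|\le1$, the segment from $x_j$ to the sign of $a_j$ has length at least $2\sigma$.
If we move $x_j$ to any point of the second half of this segment, $a\cdot x$ increases by more than $\sigma$ and we obtain a point of $D$.

So, under $\nu$, the conditional probability of $D$ given all the coordinates but the $j$-th is at least $\sigma/3$ at $x$.
By Markov's inequality and a union bound over $j$, $\nu(K_1\setminus K)\le(1+3d/\sigma)\nu(D)$.
\end{proof}

\begin{lemma}
For $d\ge8$ and $\delta\le\delta_d$, we have $\nu(D)\le4d^{-8}\delta$.
\end{lemma}

\begin{proof}
Let $u,u'$ be independent and uniform on $[-1,1]$.
Toss an independent coin, and set $v=u$ with probability $2/3$ and $v=(u+u')/2$ with probability $1/3$.
Then $v$ has density $(2-|t|)/3$.
Given $v$, the law of $u$ is symmetric about $v$.
If $\E h(u)=0$, then $\E[h(u)\,|\,u+u']=\frac12\E[h(u)+h(u')\,|\,u+u']$, as in \cite{DKS}.
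Conditioning also on the coin, we get
\begin{equation}\label{e:corr}
\E\big[\E[h(u)\,|\,v]^2\big]\le\Big(\frac23+\frac13\cdot\frac12\Big)\E h(u)^2=\frac56\,\E h(u)^2 .
\end{equation}
Let $(U,V)$ be made of $d$ independent copies of $(u,v)$. Then $U$ has law $\mu$ and $V$ has law $\nu$.
By symmetry and by convexity of the norm, $\P[U\in D\,|\,V]\ge1/2$ on the event $\{V\in D\}$.

Divide $\mathsf Q$ into $n^d$ equal cubes, with $n=8d^5$. Their $\ell^1$-diameter is $\sigma$.
Let $f$ be the indicator of the union of those which meet $D$.
Since $\|\cdot\|_K\le\|\cdot\|_1$, we have $\1_D\le f\le\1_R$.
The variables $\E[f_J(U)\,|\,V]$ are orthogonal. Applying \eqref{e:corr} in each coordinate,
\[
\nu(D)\le4\,\E\big[\E[f(U)\,|\,V]^2\big]\le4\sum_J\Big(\frac56\Big)^{|J|}\|f_J\|_2^2 .
\]
As $n\le d^6$, Theorem \ref{t:hyper} applies with $\rho=5/6$ and $\kappa=1/(60\ln d)$.
It gives $\nu(D)\le4\delta^{1+\kappa}$. Finally $\delta_d^\kappa\le d^{-8}$.
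\end{proof}

This concludes the proof of Proposition \ref{p:local}.

\section{Proof of Theorem \ref{t:main}}\label{s:main}

\subsection{Framework}

We use the notations of Section \ref{s:rcm}. When $\int\phi=1$, we set
\[
T=\phi^{*3}(0),\qquad S=\int\phi\cdot(\phi*\phi)^2,
\]
and $\omega$ denotes any number such that $\omega\ge\phi^{*4}(0)$.
Then $S\le\omega$ and, by the Cauchy--Schwarz inequality, $T^2\le\omega$.

Let $\Psi(x)$ be defined as follows. In $\xi^{0,x}$, remove the edge between $0$ and $x$ if it is present.
Then $\Psi(x)$ is the expectation of the product of the sizes of the clusters of $0$ and $x$, on the event that these clusters are distinct.

We need two formulas of Margulis--Russo type, in which derivatives are taken from the right.
When $\chi<\infty$,
\begin{equation}\label{e:russo1}
\lambda^2\partial_\lambda Z=\E\,\#\{\text{ordered pairs of Poisson points which are connected in }\xi^0\text{ but not in }\xi\}.
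\end{equation}
If moreover $\phi=\1_K+t\1_R$ with $R$ disjoint from $K$ and $t<1$, then
\begin{equation}\label{e:russo2}
\partial_t\chi=\lambda\int_R\Psi .
\end{equation}
The set of parameters $(\lambda,t)$ where $\chi$ is finite is open, and $\chi$ is locally Lipschitz on it.
See Appendix \ref{s:appendix}.

\subsection{Plan and intuition}

Roughly, $\lambda_c(K)$ is $1+T(K)$.
When $\delta(K)>\delta_d$, Theorem \ref{t:geom} leaves enough room to conclude from a lower bound on $\lambda_c(K)$ and an upper bound on $\lambda_c(Q)$.
The lower bound comes from a count of paths, in the spirit of Hall \cite{Hall}.

\begin{prop}\label{p:paths}
Assume $\int\phi=1$ and $T\le1/16$. If $\lambda(1-T+2S)<1$, then
\[
\chi\le1+\frac\lambda{1-\lambda(1-T+2S)} .
\]
In particular $\lambda_T\ge1+T-2S$.
\end{prop}

When $\delta(K)$ is very small, no expansion of $\lambda_c$ is accurate enough.
We then interpolate between $K$ and $Q$ and compare the two partial derivatives of $\chi$, as Aizenman and Grimmett do \cite{AG}.
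Their local surgery would lose constant factors, whereas we need the ratio of the derivatives up to an error much smaller than $\alpha$.
The next result has this precision. It also gives the upper bound on $\lambda_c(Q)$.

\begin{prop}\label{p:pivotal}
There exist $\omega_0>0$ and $C$ such that the following holds for $d\ge32$, $\int\phi=1$ and $\omega\le\omega_0$.
\begin{enumerate}
\item $\lambda_T\le1+T+C\omega$.
\item If $1/\omega\le\chi<\infty$, then $|\lambda-1-T|\le C\omega$ and, for all $x$,
\begin{align}
\lambda\partial_\lambda\chi&\le\chi^2(1-T+C\omega),\label{e:vertex}\\
\Psi(x)&\ge\chi^2\big(1-3\lambda\phi^{*2}(x)-C\phi^{*3}(x)-C\omega\big).\label{e:edge}
\end{align}
\end{enumerate}
\end{prop}

We will combine it with Proposition \ref{p:local} to obtain the following.

\begin{prop}\label{p:near}
For $d$ large enough and $K\in\cK(d)$ with $\delta(K)\le\delta_d$,
\[
\lambda_c(K)\ge\lambda_c(Q)\exp\Big(\frac{\alpha\,\delta(K)}{300d}\Big).
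\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{t:main} using Propositions \ref{p:paths}, \ref{p:pivotal} and \ref{p:near}]
Let $d$ be large. With $\phi=\1_Q$ and $\omega=\beta$, we get
\[
1+\alpha-2\beta\le\lambda_c(Q)\le1+\alpha+C\beta .
\]
If $\delta(K)\le\delta_d$, the theorem follows from Proposition \ref{p:near} and $\lambda_c(Q)\ge1$.

Assume $\delta(K)>\delta_d$ and take $\phi=\1_K$.
By Theorem \ref{t:geom}, $T\ge\alpha(1+u)$ with $u=e^{-C(\ln d)^2}\delta(K)\le1$.
By \eqref{e:young} we have $T\le1/16$ and
\[
S\le T^{1/2}\Big(\int g_K^3\Big)^{1/2}\le T^{1/2}\alpha^{3/4}\le T\alpha^{1/4}.
\]
Therefore
\[
\lambda_c(K)-\lambda_c(Q)\ge\alpha(1+u)(1-2\alpha^{1/4})-\alpha-C\beta\ge\alpha\big(u-4\alpha^{1/4}-C(8/9)^d\big).
\]
As $u\ge e^{-C(\ln d)^2}\delta_d$, this is at least $\alpha u/2$ for $d$ large enough.
\end{proof}

\subsection{Proof of Proposition \ref{p:paths}}

In a shortest path, two vertices which are two steps apart are not adjacent.
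The expected number of paths of length $n\ge1$ from $0$ with this property is $\lambda^n\langle1,\cA^{n-1}1\rangle$.
Here the scalar product is that of $L^2(\phi(x)\d x)$, and
\[
\cA f=\langle1,f\rangle-\cB f,\qquad\cB f(x)=\int\phi(x+y)f(y)\phi(y)\d y .
\]
It thus suffices to prove $\|\cA\|\le1-T+2S$.

The kernel of $\cA$ is symmetric and non-negative, so $\|\cA\|$ is the supremum of $\langle f,\cA f\rangle$ over unit vectors.
We have $\langle1,\cB1\rangle=T$ and $\|\cB1\|^2=S$.
The Hilbert--Schmidt norm of $\cB$ is at most $\sqrt T\le1/4$.
Write $f=a+f_0$, with $a$ constant and $f_0$ orthogonal to $1$. Then
\[
\langle f,\cA f\rangle\le(1-T)a^2+2\sqrt S\,|a|\,\|f_0\|+\frac14\|f_0\|^2\le(1-T+2S)a^2+\frac34\|f_0\|^2 .
\]
This is at most $(1-T+2S)\|f\|^2$. \qed

\subsection{Proof of Proposition \ref{p:pivotal}}

\subsubsection{A differential inequality}

The following is a continuum version of an inequality of Aizenman and Newman \cite{AN}.

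\begin{lemma}\label{l:AN}
Assume $\int\phi=1$, $0<\lambda\le2$ and $\chi<\infty$. With $\Theta=\tau^{*4}(0)$,
\[
\partial_\lambda Z\ge\big(1-18\sqrt\Theta-18\Theta\big)Z^2 .
\]
\end{lemma}

\begin{proof}
Consider a pair $(a,b)$ in \eqref{e:russo1}. The point $a$ belongs to $\cC\setminus\{0\}$.
Condition on its cluster $V$ in $\xi$, which is contained in $\cC\setminus\{0\}$.
By the stopping set property, the expected number of possible $b$ is $\chi_V(0)-1$.
By \eqref{e:thin} and \eqref{e:tree},
\[
\lambda^2\partial_\lambda Z\ge(\chi-1)^2-\lambda\chi\,\E\Big[\#\cC\sum_{u\in\cC\setminus\{0\}}\tau*\phi(u)\Big]
\ge\lambda^2Z^2-\lambda^2\chi^2\big(2\tau^{*2}*\phi+\lambda\tau^{*3}*\phi\big)(0).
\]
We have $\tau^{*2}*\phi(0)\le\|\tau^{*2}\|_2\|\phi\|_2\le\sqrt\Theta$ and $\tau^{*3}*\phi(0)\le\Theta$.
Finally $Z\ge1$, so $\chi\le3Z$.
\end{proof}

\subsubsection{A bound which holds up to the critical point}

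\begin{lemma}\label{l:square}
There exist $\omega_0>0$ and $C_0$ such that, if $d\ge32$, $\int\phi=1$ and $\omega\le\omega_0$, then $\lambda_T\le2$ and
\[
\sup_x\tau^{*4}(x)\le C_0\,\omega\qquad\text{for all }\lambda<\lambda_T .
\]
\end{lemma}

Bounds of this type are usually obtained by the lace expansion \cite{HHLM,DH}.
We give a direct proof, which needs no regularity of $\phi$ and is uniform in $\phi$.
The idea of using $\tau/Z$ as the step of a random walk, in an induction on $\lambda$, comes from Duminil-Copin and Panis \cite{DP} and from Duminil-Copin, Markar, Panis and Slade \cite{DMPS}.
The quantity we propagate is the volume of a level set of the Fourier transform.

\begin{proof}
On the Fourier side, norms and volumes refer to the measure $\d k/(2\pi)^d$.
If $f\in L^1\cap L^2$ is even and non-negative, then $\|\hat f\|_{2n}^{2n}=f^{*2n}(0)=\sup f^{*2n}$.
In particular, $\|\hat f\|_4$ and $\|\hat f\|_8$ are non-decreasing in $f$.

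Set $\lambda_0=0$ and $\lambda_{j+1}=\lambda_j+15/(16Z_j)$, where $\tau_j=\tau_{\lambda_j}$ and $Z_j=\int\tau_j$.
Thus $\tau_0=\phi$ and $Z_0=1$. Write
\[
p_j=\tau_j/Z_j,\qquad E_j=\{k:\hat p_j(k)>1/4\}.
\]
We prove by induction on $j$ that
\begin{equation}\label{e:induction}
15^j\le Z_j\le16^j,\qquad|E_j|\le256\cdot2^{-dj}\omega .
\end{equation}
For $j=0$ this follows from Markov's inequality and $\|\hat\phi\|_4^4\le\omega$.
Assume that \eqref{e:induction} holds up to $j$. Then $\lambda_{j+1}\le2$.
By \eqref{e:sprinkle}, for $i\le j$ we have $\tau_{i+1}\le\sigma_i$, where
\[
\sigma_i=Z_i\sum_{n\ge0}\Big(\frac{15}{16}\Big)^np_i^{*(n+1)},\qquad\int\sigma_i=16Z_i,\qquad\hat\sigma_i=\frac{\hat\tau_i}{1-\frac{15}{16}\hat p_i}.
\]

\emph{Step 1: norms.}
Outside $E_i$ we have $|\hat\sigma_i|\le\frac43|\hat\tau_i|$. On $E_i$ we have $|\hat\sigma_i|\le16^{i+1}$.
As $d\ge32$, $|E_i|^{1/8}\le2\cdot16^{-i}\omega^{1/8}$. Hence
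\[
\|\hat\tau_{i+1}\|_8\le\|\hat\sigma_i\|_8\le\frac43\|\hat\tau_i\|_8+32\,\omega^{1/8}.
\]
Since $\|\hat\phi\|_8\le\omega^{1/8}$, this gives $\|\hat\tau_i\|_8\le97(4/3)^i\omega^{1/8}$.
Next, $|\hat\sigma_i-\hat\tau_i|\le15\hat\tau_i^2/Z_i$, so that
\[
\|\hat\tau_{i+1}\|_4\le\|\hat\sigma_i\|_4\le\|\hat\tau_i\|_4+15\cdot97^2\Big(\frac{16}{135}\Big)^i\omega^{1/4}.
\]
The increments are summable. So there is an absolute constant $C_0$ such that
\begin{equation}\label{e:square}
\sup\tau_\lambda^{*4}\le C_0\,\omega\qquad\text{for all }\lambda\le\lambda_{j+1}.
\end{equation}

\emph{Step 2: growth of $Z$.}
Let $\epsilon=1/3000$. We choose $\omega_0$, depending only on $C_0$, so that Lemma \ref{l:AN} and \eqref{e:square} give $\partial_\lambda Z\ge(1-\epsilon)Z^2$ on $(0,\lambda_{j+1}]$.
Integrating the derivative of $1/Z$ between $\lambda_j$ and $\lambda_{j+1}$, we obtain
\[
15Z_j\le\frac{16Z_j}{1+15\epsilon}\le Z_{j+1}\le16Z_j .
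\]

\emph{Step 3: the level set.}
Let $q=\sigma_j/(16Z_j)$. This is a probability density, and $p_{j+1}\le(1+15\epsilon)q$.
Hence $\|p_{j+1}-q\|_1\le30\epsilon=0.01$. If $k\in E_{j+1}$, then
\[
\frac{\hat p_j(k)}{16-15\hat p_j(k)}=\hat q(k)>0.24,
\]
which implies $\hat p_j(k)>13/16$.
As $1-\cos2u\le4(1-\cos u)$, we deduce $1-\hat p_j(2k)<3/4$, that is $2k\in E_j$.
Thus $|E_{j+1}|\le2^{-d}|E_j|$, and the induction is complete.

Since $Z_j$ is finite and tends to infinity, $\lambda_j$ increases to $\lambda_T$. The lemma follows from \eqref{e:square}.
\end{proof}

\subsubsection{Pivotal edges}

From now on $\lambda<\lambda_T\le2$.
By Lemma \ref{l:square} and $\phi\le\tau$, any convolution of four factors, each equal to $\phi$ or $\tau$, is at most $C_0\omega$.
With \eqref{e:first}, this gives
\begin{equation}\label{e:expand}
\tau*\phi*\phi\le\tau*\tau*\phi\le\phi^{*3}+C\omega,\qquad\tau*\phi\le\phi^{*2}+2\phi^{*3}+C\omega .
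\end{equation}
Condition on the cluster $\cC$ of $0$ in $\xi^0$. By the stopping set property,
\[
\Psi(x)=\E\Big[\#\cC\cdot\chi_\cC(x)\prod_{u\in\cC\setminus\{0\}}\big(1-\phi(x-u)\big)\Big].
\]
By \eqref{e:thin} and then \eqref{e:tree},
\begin{align*}
\Psi(x)&\ge\chi\,\E\Big[\#\cC\Big(1-\lambda\tau*\phi(x)-\sum_{u\in\cC\setminus\{0\}}(\phi+\lambda\tau*\phi)(x-u)\Big)\Big]\\
&\ge\chi^2\Big(1-\big(3\lambda\tau*\phi+3\lambda^2\tau^{*2}*\phi+\lambda^3\tau^{*3}*\phi\big)(x)\Big).
\end{align*}
Together with \eqref{e:expand}, this proves \eqref{e:edge}.

\subsubsection{The value of $\lambda$}

Write $\chi^*=\chi_{\{0\}}$ and $I=\lambda\int\phi\chi^*$. By \eqref{e:thin},
\begin{equation}\label{e:star}
\chi^*(y)\ge\chi\big(1-\lambda\tau*\phi(y)\big).
\end{equation}
Let $y$ be a neighbour of $0$ and let $b$ be a Poisson point.
Say that $y$ \emph{leads to} $b$ if $b=y$, or if $y$ is joined to $b$ in $\xi$ by a path which contains no other neighbour of $0$.
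Let $n(b)$ be the number of such $y$.
Then $n(b)\ge1$ exactly when $b\in\cC\setminus\{0\}$, and $\E\sum_bn(b)=I$.

If two distinct neighbours $y,y'$ lead to $b$, there is a third vertex $w$ with disjoint connections to $y$, $y'$ and $b$ (possibly $w=b$). Hence
\[
\E\sum_bn(b)(n(b)-1)\le\lambda^3\chi\cdot(\phi*\tau*\tau*\phi)(0)\le C\omega\chi .
\]
As $n\le\1_{n\ge1}+n(n-1)$ for every integer $n\ge0$, we obtain
\begin{equation}\label{e:I}
I\le\chi(1+C\omega).
\end{equation}
On the other hand, \eqref{e:star} and \eqref{e:expand} give $I\ge\lambda\chi(1-\lambda T-C\omega)$.
Therefore $\lambda\le1+\lambda^2T+C\omega$.
This gives first $\lambda\le1+4T+C\omega$ and then, since $T^2\le\omega$,
\[
\lambda\le1+T+C\omega .
\]
This proves Item 1.
Assume now $\chi\ge1/\omega$.
We can suppose $\omega_0\le1/256$, so that Proposition \ref{p:paths} applies. It shows that $1-\lambda(1-T+2S)\le4\omega$.
Hence $\lambda\ge1+T-C\omega$.

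\subsubsection{Pivotal vertices}

Consider a pair $(a,b)$ in \eqref{e:russo1}.
Choose a neighbour $y$ of $0$ which leads to $a$ and a neighbour $z$ which leads to $b$.
Since $a$ and $b$ are not connected in $\xi$, the vertices $y$ and $z$ are distinct and not adjacent, and the two paths are disjoint.
The points which are not adjacent to $0$ form a Poisson process of intensity $\lambda(1-\phi)$.
Conditioning on the cluster of $y$ in this process can only thin the cluster of $z$. Thus
\[
\lambda^2\partial_\lambda Z\le\lambda^2\iint\phi(y)\phi(z)\big(1-\phi(y-z)\big)\chi^*(y)\chi^*(z)\d y\d z .
\]
By \eqref{e:star},
\[
\iint\phi(y)\phi(z)\phi(y-z)\chi^*(y)\chi^*(z)\d y\d z\ge\chi^2\big(T-2\lambda\,\phi^{*3}*\tau(0)\big)\ge\chi^2(T-C\omega).
\]
With \eqref{e:I}, we get $\lambda^2\partial_\lambda Z\le\chi^2(1-\lambda^2T+C\omega)$.
Now $\lambda\partial_\lambda\chi=\chi-1+\lambda^2\partial_\lambda Z$.
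When $\chi\ge1/\omega$ we have $\chi\le\omega\chi^2$ and $\lambda^2\ge1-C\omega$.
This proves \eqref{e:vertex} and concludes the proof of Proposition \ref{p:pivotal}.

\subsection{Proof of Proposition \ref{p:near}}

\paragraph{Setup.}
Let $\delta=\delta(K)$. We can assume $\delta>0$.
Let $K'$ be the well placed image of $K$ given by Lemma \ref{l:position}, and let $R=Q\setminus K'$.
For $t\in[0,1]$ set
\[
\phi_t=\1_{K'}+t\1_R,\qquad m_t=\int\phi_t=1-(1-t)\delta,\qquad\gamma=\frac{\alpha\delta}{300d}.
\]
Let $\chi(\lambda,t)$ be the expected cluster size for $\phi_t$.
After a dilation, this model has intensity $\tilde\lambda=m_t\lambda$ and connection function $\tilde\phi(x)=\phi_t(m_t^{1/d}x)$, whose integral is $1$.
We have
\[
\tilde\phi^{*n}(x)=m_t^{1-n}\phi_t^{*n}(m_t^{1/d}x)\le m_t^{1-n}\1_Q^{*n}(m_t^{1/d}x).
\]
For $d$ large enough, Proposition \ref{p:pivotal} therefore applies to $\tilde\phi$ with $\omega=2\beta$.
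By \eqref{e:union}, the corresponding value of $T$ satisfies $\alpha(1-2\delta)\le T\le2\alpha$.

\paragraph{Comparison of the derivatives.}
Assume $t<1$ and $1/\omega\le\chi(\lambda,t)<\infty$. We claim that
\begin{equation}\label{e:compare}
\partial_t\chi\ge\Big(\frac\delta{m_t}+\gamma\Big)\lambda\partial_\lambda\chi .
\end{equation}
In the original coordinates, \eqref{e:edge} gives
\[
\Psi\ge\chi^2\Big(1-3\frac{\tilde\lambda}{m_t}g_Q-C\1_Q^{*3}-C\beta\Big).
\]
We integrate this over $R$.
We have $\tilde\lambda/m_t\le1+C\alpha+C\delta$, and the integral of $g_Q$ is bounded by Proposition \ref{p:local}.
By \eqref{e:cube} and the Cauchy--Schwarz inequality, $\int_R\1_Q^{*3}\le\delta\sqrt{\alpha\beta}$.
As $\alpha^2\le\beta\le\sqrt{\alpha\beta}$, we obtain
\[
\int_R\Psi\ge\chi^2\delta\Big(1-2\alpha+\frac\alpha{200d}-C\alpha\delta-C\sqrt{\alpha\beta}\Big).
\]
By \eqref{e:vertex} and $\tilde\lambda\ge1+T-C\beta$,
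\[
\frac{\tilde\lambda\chi^2}{\lambda\partial_\lambda\chi}\ge\frac{1+T-C\beta}{1-T+C\beta}\ge1+2\alpha-4\alpha\delta-C\beta .
\]
When we multiply these two bounds, the terms $\pm2\alpha$ cancel. By \eqref{e:russo2},
\[
\frac{m_t\,\partial_t\chi}{\lambda\partial_\lambda\chi}\ge\delta\Big(1+\alpha\Big(\frac1{200d}-C\delta_d-C(8/9)^{d/2}\Big)\Big)\ge\delta+\gamma
\]
for $d$ large enough. As $m_t\le1$, this proves \eqref{e:compare}.

\paragraph{Integration.}
For $s>0$ and $t\in[0,1]$, define
\[
F(s,t)=\chi\Big(\frac{s\,e^{(1-t)\gamma}}{m_t},\,t\Big).
\]
The function $F$ is locally Lipschitz on the open set where it is finite.
By \eqref{e:compare}, $\partial_tF\ge0$ at almost every point of this set where $F>1/\omega$.
By Fubini's theorem and continuity, $t\mapsto\max(F(s,t),1/\omega)$ is non-decreasing on every interval on which it is finite.

Let $s<\lambda_c(Q)=\lambda_T(Q)$, so that $F(s,1)<\infty$.
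Let $t_*$ be the infimum of the $t$ such that $F(s,\cdot)$ is finite on $[t,1]$.
On $(t_*,1]$, $F(s,\cdot)$ is bounded by $\max(F(s,1),1/\omega)$.
By \eqref{e:sprinkle}, there is thus a fixed $h>0$ by which the intensity can be increased, at every point of this part of the curve, without making $\chi$ infinite.
As $\chi$ is non-decreasing in $t$, we deduce $F(s,t_*)<\infty$. By openness, $t_*=0$.

Finally, $F(s,0)$ is the expected cluster size for the grain $K$ at intensity $se^\gamma$.
Therefore $\lambda_c(K)\ge se^\gamma$, and we let $s$ increase to $\lambda_c(Q)$. \qed

\appendix

\section{Some details on the differential formulas}\label{s:appendix}

To increase $\lambda$ by $h$, we add an independent Poisson process of \emph{new} vertices.
To increase $t$ by $h$, we use independent uniform marks on the pairs whose difference lies in $R$. An edge is \emph{new} if its mark lies in $(t,t+h]$.

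\paragraph{Regularity.}
Cut a self-avoiding path at its new elements and apply the BK inequality. This gives
\[
Z(\lambda+h,t)\le\frac Z{1-hZ},\qquad\chi(\lambda,t+h)\le\frac\chi{1-h\lambda|R|\chi},
\]
where $Z$ and $\chi$ on the right are taken at $(\lambda,t)$, provided the denominators are positive.
With monotonicity in both parameters, this shows that $\{\chi<\infty\}$ is open and that $Z$ and $\chi$ are locally Lipschitz on it.

\paragraph{Equalities \eqref{e:russo1} and \eqref{e:russo2}.}
The same geometric series show that paths with at least two new elements contribute $O(h^2)$.
The configurations in which two different new elements join the old cluster of $0$ to the same old cluster also contribute $O(h^2)$, because $\E(\#\cC)^2\le\chi^3$ by \eqref{e:tree}.
To first order, the increment is therefore obtained by counting the new elements which create a connection on their own.

For vertices, this gives
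\[
\partial_\lambda Z=\iint\P[\text{adding a vertex at }u\text{ connects }0\text{ to }x\text{, which were not connected}]\d u\d x .
\]
Translating $u$ to the origin and using the Mecke equation, we get \eqref{e:russo1}.

For edges, we count the triples $(u,v,b)$ such that $u\in\cC$, $v\notin\cC$, the edge $uv$ is new and $b$ lies in the old cluster of $v$.
By the Mecke equation and translation invariance, we can move the origin to $u$.
The former origin then ranges over the old cluster of $u$.
The expected number of triples is thus $h\lambda\int_R\Psi$, which gives \eqref{e:russo2}.

\end{document}
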